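# Glauber dynamics and the hydrodynamic limit of large random plane partitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Markov chain on plane partitions, or lozenge tilings, that adds and removes one cube at a time and is reversible for the weights $q^{\text{volume}}$. We prove that under diffusive scaling its height function converges to an anisotropic mean curvature flow with Green–Kubo mobility, as predicted by Spohn. The initial surface is arbitrary, and frozen regions are allowed. As a consequence, the chain started from the empty plane partition reaches the equilibrium limit shape on the diffusive time scale.

## 1. Introduction

This paper is about the *Glauber dynamics* of plane partitions.

A plane partition $\Pi$ is a finite pile of unit cubes in the corner of a room, and $|\Pi|$ is the number of cubes. By MacMahon's formula the weights $q^{|\Pi|}$, $0<q<1$, have total mass $\prod_{n\ge1}(1-q^n)^{-n}$. For $q=e^{-1/N}$ and $N\to\infty$ the resulting measure has a limit shape [CK] and a bulk limit [OR]. Vuletić [V] found the corresponding bulk limit for strict plane partitions. For general boundary conditions see [CKP], [A].

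These results describe equilibrium, and they do not say how a large pile gets there. The natural dynamics adds each addable cube with rate $q^{1/2}$ and removes each removable cube with rate $q^{-1/2}$. For $q=1$ it is the zero temperature dynamics of a monotone interface in the three-dimensional Ising model. Spohn [Sp] predicted that such interfaces follow a deterministic curvature flow on the time scale $N^2$. We prove this prediction.

Let $e_1=(1,0)$, $e_2=(0,1)$, $e_3=(-1,-1)$. A *height function* is a map $h:\mathbb Z^2\to\mathbb Z$ such that
$$n_1(x)=h(x+e_1)-h(x),\quad n_2(x)=h(x+e_2)-h(x),\quad n_3(x)=1+h(x+e_3)-h(x)$$
take values in $\{0,1\}$. Equivalently, the cubes $(k-x_1,k-x_2,k)$ with $k\le h(x)$ form an order ideal in $\mathbb Z^3$. The variables $n_i$ mark the three types of lozenges. The empty plane partition has height function $h_\emptyset(x)=\max(0,x_1,x_2)$. Adding a cube replaces $h$ by $h+1_x$.

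Let $\mathcal N$ be the open triangle of slopes $p=(p_1,p_2)$ for which $p_1$, $p_2$ and $p_3=1-p_1-p_2$ are positive. Each $p\in\mathcal N$ has an ergodic Gibbs measure $\mathsf P_p$ and a surface tension $\sigma(p)$, see the Appendix. The Hessian $\sigma''$ defines the elliptic operator
$$\mathcal A_p=\sum_{j,k=1}^2\sigma_{jk}(p)\,\partial_j\partial_k=\pi\sum_{i=1}^3\cot(\pi p_i)\,\partial_{e_i}^2 .$$
A function is *local* if it depends on finitely many $n_i(x)$. We write $\tau_y$ for translations. The *mobility* is given by the Green–Kubo formula in variational form,
$$\mu(p)=\inf_{g\text{ local}}\mathsf E_p\Big[\Big(1+\sum_y\big(g(\tau_y(h+1_0))-g(\tau_yh)\big)\Big)^2;\ h+1_0\text{ is a height function}\Big].$$
For $q=e^{-c/N}$ the predicted equation is
$$\partial_tu=\mu(\nabla u)\big(\mathcal A_{\nabla u}u-c\big).\tag{1.1}$$

Its coefficients degenerate on $\partial\mathcal N$, that is, in frozen regions. It turns out that no equation is needed there.

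**Definition.** A *solution* of (1.1) in an open set $D$ is a continuous function $u$ on $\mathbb R^2\times[0,\infty)$ with the following two properties.

1. $u(x,t)-u(y,t)\le h_\emptyset(x-y)$ for all $x,y,t$.
2. Let $\psi$ be smooth, and let $u-\psi$ have a local maximum (minimum) at a point of $D\times(0,\infty)$ where $\nabla\psi\in\mathcal N$. Then at that point $\partial_t\psi$ is at most (at least) $\mu(\nabla\psi)(\mathcal A_{\nabla\psi}\psi-c)$.

For a process $h^N_t$ put $u_N(x,t)=N^{-1}h^N_{N^2t}(\lfloor Nx\rfloor)$.

**Theorem A.** *The mobility is positive and continuous on $\mathcal N$. Let $c\in\mathbb R$, and let $D$ be a bounded open set equal to the interior of its closure. Run the Glauber dynamics with $q=e^{-c/N}$ at the sites of $ND$, keeping all other heights fixed. Assume that the initial height functions satisfy $u_N(\cdot,0)\to u_0$ locally uniformly.*

*Then (1.1) has exactly one solution $u$ in $D$ that equals $u_0$ for $t=0$ and for $x\notin D$. Almost surely, $u_N\to u$ locally uniformly on $\mathbb R^2\times[0,\infty)$.*

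The equilibrium limit shape of plane partitions is $u_*(x)=2F(e^{x_1/2},e^{x_2/2},1)$, where $F$ is the Ronkin function (5.1).

**Theorem B.** *Run the Glauber dynamics on all plane partitions with $q=e^{-1/N}$, starting from the empty one. Almost surely, $u_N$ converges locally uniformly to a deterministic solution $u$ of (1.1) in $\mathbb R^2$ with $c=1$. Moreover, $u(\cdot,t)\to u_*$ uniformly as $t\to\infty$.*

Equations of this type were derived earlier for the Ginzburg–Landau interface [FS] and for the two-dimensional Ising model at zero temperature [LST]. The closest result is due to Laslier and Toninelli [LT2]. They treated a lozenge dynamics with long jumps, whose rates are tuned to satisfy a gradient condition, on a torus and without frozen regions. The single-cube dynamics is not of gradient type, and its hydrodynamic limit is discussed as an open problem in [T2]. To our knowledge, the earlier results for it are bounds on relaxation and mixing times, sharp up to factors $N^{o(1)}$ [CMT], [LT1]; see [AT] for the hexagon. We work with ordinary plane partitions and do not treat the weighted strict ones of [V].

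The usual approach to nongradient systems, due to Varadhan [Va], classifies closed forms on the configuration space by means of a sharp spectral gap. We replace the gap by a Bochner formula, in the spirit of the Helffer–Sjöstrand representation, and by the Perron–Frobenius principle.

We combine this with Wilson's identity [W] for the tower moves of [LRS], and with an $L^2$ version of Yau's relative entropy method [Y]. This determines the motion of very small deformations of a plane, provided that they are sums of three one-dimensional profiles. Every quadratic form is such a sum, so these deformations suffice as barriers. The last step then follows the scheme of Barles and Souganidis [BS].

Section 2 contains the equilibrium estimates. Section 3 studies the mobility. Section 4 analyzes small deformations and proves Theorems A and B. Section 5 is an appendix that states the known results we use.

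## 2. Measure on periodic height functions

Until the end of Section 4.1 we consider a sequence with
$$L\to\infty,\qquad A\sim L^{1/13},\qquad \varepsilon=A/L^2,\qquad p^L\to p\in\mathcal N .$$
The symbols $\mathcal A$, $\mu$, $\sigma''$ denote values at $p$. An event is *negligible* if, for every $K$, its probability is at most $e^{-KA^2}$ for large $L$. The constants in Lemmas 2.1 and 2.2(b) are uniform for $p$ in compact subsets of $\mathcal N$.

### 2.1. The measure

Let $\mathbb T_L=\mathbb Z^2/L\mathbb Z^2$ and $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. A height function is *periodic* if the $n_i$ are functions on $\mathbb T_L$. Put $\nu_i=\sin\pi p_i^L$. Let $\mathbb P_\nu$ be the measure on periodic height functions modulo constants with weights $\prod_{i,x}\nu_i^{n_i(x)}$, and set
$$\Lambda(a)=\log\mathbb E_\nu\exp\sum_{i,x}a_i(x)\big(n_i(x)-p_i^L\big).$$

**Lemma 2.1.** *(a) There is $a_0>0$ such that, for $|a|\le a_0$ and $8\le\ell\le L$,*
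$$\Lambda(a)\le C\log\ell\,\Big(L^2\ell^{-2}+\sum_{i,x}a_i(x)^2\Big).$$
*(b) Let $b:\mathbb T^2\to\mathbb R^2$ be smooth, $a_j(x)=\frac ALb_j(x/L)$ for $j=1,2$, and $a_3=0$. Then*
$$\Lambda(a)\le\frac{A^2}2\int b\cdot(\sigma'')^{-1}b+o(A^2).$$

*Proof.* We use coherent states, as in the Berezin–Lieb inequality. Shift $a_2$ and $a_3$ by one step, so that $a_i(x)$ belongs to the $i$th edge of the triangle $(x,x+e_1,x-e_3)$. This affects neither statement. Let $K$ be one of the four operators (5.2) with weights $\nu_i(x)=\nu_ie^{a_i(x)}$.

Choose a real function $\chi$, supported in a square of side $\ell/2$, with $\sum\chi^2=1$ and $\sum|\nabla\chi|^2\le C\ell^{-2}$. Under the probability weights $\chi(\cdot-y)^2$, let $\bar a(y)$ and $\operatorname{var}(y)$ be the mean and variance of $a$, and let $\bar\nu(y)$ be the mean of $\nu(\cdot)$.

The unit vectors $\phi_{y,\zeta}(x)=\chi(x-y)\zeta^{x-y}$, where $y\in\mathbb T_L$ and $|\zeta_1|=|\zeta_2|=1$, resolve the identity. Jensen's inequality gives
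$$\log\det K^*K\le\sum_y\int\log\|K\phi_{y,\zeta}\|^2\,d\zeta .$$
Write $K\phi=P_{\bar\nu(y)}(\zeta)\phi+E$ and $r=\ell^{-2}+\operatorname{var}(y)$. Then $\|E\|^2\le Cr$. Also $|\langle\phi,E\rangle|\le Cr$, because $\nu(\cdot)-\bar\nu(y)$ has mean zero and
$$\sum_x\chi(x)\big(\chi(x+e)-\chi(x)\big)=-\tfrac12\sum_x\big(\chi(x+e)-\chi(x)\big)^2 .$$
Hence $\|K\phi\|^2\le|P_{\bar\nu(y)}(\zeta)|^2+Cr$.

For small $a_0$ the function $P_{\bar\nu(y)}$ has two transversal zeros. The integral is therefore at most $2F(\bar\nu(y))+Cr\log\ell$. We have $\log\bar\nu_i(y)=\log\nu_i+\bar a_i(y)+O(\operatorname{var}(y))$, and the unperturbed partition function is at least $e^{L^2F(\nu)}$ by (5.3). Thus
$$\log\mathbb E_\nu e^{\sum a_in_i}\le\sum_y\big[F(\nu e^{\bar a(y)})-F(\nu)\big]+C\log\ell\,\Big(L^2\ell^{-2}+\sum_y\operatorname{var}(y)\Big).$$

Now expand $F$ to second order. The linear terms add up to $\sum p_i^La_i(x)$. Since $\sum_y(|\bar a(y)|^2+\operatorname{var}(y))=\sum|a|^2$, we get (a). For (b) take $\ell=L/\sqrt A$. Then $\operatorname{var}(y)\le CA/L^2$, so the error term is $O(A\log L)$. The quadratic terms give the stated integral. ∎

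A periodic height function has a slope $s\in L^{-1}\mathbb Z^2$, for which $\tilde h(x)=h(x)-s\cdot x$ is periodic. From now on $s$ denotes the most likely slope under $\mathbb P_\nu$. Its probability is at least $(L+1)^{-2}$. Lemma 2.1(a) with $a_j\equiv\pm1/L$ and $\ell=L$ then shows that
$$|s-p^L|\le CL^{-1}\log L.\tag{2.1}$$

Let $\mathcal S$ be the set of periodic height functions of slope $s$, and let $\bar h$ be the average of $\tilde h$ over $\mathbb T_L$. Let $\mathbb P_L$ be the uniform measure on $\{h\in\mathcal S:0\le\bar h<1\}$, and let $\varpi$ be the mass of one of its points. On events invariant under adding constants we have $\mathbb P_L\le(L+1)^2\mathbb P_\nu$.

For smooth $v$ on $\mathbb T^2$ put $I(v)=-\frac12\int v\,\mathcal Av$. Summation by parts and Lemma 2.1(b) with $b=\sigma''\nabla v$ give
$$\log\mathbb E_L\exp\Big(-\varepsilon\sum_x(\mathcal Av)(x/L)\,\tilde h(x)\Big)\le A^2I(v)+o(A^2).\tag{2.2}$$
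The discretization errors here are $O(A\log L)$, by (2.1) and $|\tilde h|\le CL$. The bound is uniform on bounded subsets of $C^3$.

### 2.2. Typical configurations

A *run* is a maximal sequence of sites $x,x+e_i,x+2e_i,\dots$ on which $n_i=0$.

Divide $\mathbb T_L$ into $n=\lfloor A^{3/4}\rfloor^2$ rectangles $Q$ with sides comparable to $L/\sqrt n$, and choose a site $y_Q$ in each. For a continuous function $w$ on $\mathbb T^2$ let $w_Q=L^{-2}\sum_{x\in Q}w(x/L)$.

**Lemma 2.2.** *The following hold under $\mathbb P_L$, for every $\eta>0$.*

*(a) Let $g$ be local and let $\mathcal W\subset C(\mathbb T^2)$ be compact. Outside a negligible event,*
$$\Big|L^{-2}\sum_xw(x/L)g(\tau_xh)-\mathsf E_pg\int w\Big|\le\eta\quad\text{for all }w\in\mathcal W .$$

*(b) Outside an event of probability at most $e^{-L^{1/3}}$, for all $K\ge K_0$, the fourth powers of the lengths of the runs longer than $K$ sum to at most $CL^2/K$.*

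*(c) The event $\big|\sum_Qw_Q\tilde h(y_Q)-L^{-2}\sum_xw(x/L)\tilde h(x)\big|\ge\eta A$ is negligible.*

*(d) With probability tending to one, $\max|\tilde h|\le A^{1/2}$.*

*Proof.* (a) Suppose that along a subsequence the bad event has probability $e^{-o(L^2)}$, and condition on it. By (5.3) and the choice of $s$, the conditioned measure has entropy at least $-L^2\sigma(p)-o(L^2)$.

Average this measure over translations and take a local limit. The limit has mean slope $p$. By subadditivity its specific entropy is at least $-\sigma(p)$, so it is $\mathsf P_p$. The ergodic theorem for $\mathsf P_p$ now shows that, under the conditioned measure, the averages of $g$ over most large blocks are close to $\mathsf E_pg$. This contradicts the conditioning.

(b) Let $k\le L$ be a large power of two and $M=\lceil L^2k^{-5}\rceil$. Fix $M$ disjoint segments of length $k$ in direction $e_i$. Apply Lemma 2.1(a) with $\ell=\min(k^3,L)$, taking $a_i=-c_1/\log k$ on these segments and $a=0$ elsewhere. Note that $L^2\ell^{-2}\le M$. For small $c_1$, the probability that $n_i$ vanishes on all the segments is at most $e^{-c_2Mk/\log k}$.

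There are at most $e^{CM\log k}$ choices of segments, and $Mk\ge L^{2/5}$. So, outside an event of the stated probability, there are at most $L^2k^{-5}$ runs of length at least $k$ in each direction, for all such $k$. Now sum over $k$.

(c) Join each $x\in Q$ to $y_Q$ by a lattice path that stays within bounded distance of the straight segment. An edge at distance $r$ from $y_Q$ lies on at most $C|Q|/(1+r)$ of these paths. The difference in (c) therefore equals $\sum a_j(x)(n_j(x)-s_j)$, with
$$|a|\le C/n,\qquad \sum a^2\le Cn^{-1}\log L,\qquad \sum|a|\le CL .$$
Apply Lemma 2.1(a) to $\pm A^{5/4}a$ with $\ell=L$, and use (2.1). The probability is at most $\exp(-\eta A^{9/4}/2+CA\log^2L)$.

(d) Use the same paths with one rectangle, $w=1$ and an arbitrary site $y$. Lemma 2.1(a) gives $\mathbb P_L(|\tilde h(y)-\bar h|\ge z)\le e^{-c_3z+C\log^2L}$. Take a union bound over $y$. ∎

In particular, (a) shows that $\mathbb P_L$ converges locally to $\mathsf P_p$.

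## 3. The mobility

### 3.1. Harmonic forms

A *flip* is a pair $\mathfrak f=(h,x)$ such that both $h$ and $h+1_x$ are height functions. It leads from $h$ to $h+1_x$ and adds one cube.

Two flips $(h,x)$ and $(h,y)$ with $x\ne y$ span a *square*. Its unit circulation equals $+1$ on $(h,x)$ and $(h+1_x,y)$, and $-1$ on $(h,y)$ and $(h+1_y,x)$. For a function $\omega$ on flips, $\operatorname{curl}\omega$ is its sum against this circulation. The divergence $\operatorname{div}\omega(h)$ is the sum of $\omega$ over flips from $h$ minus the sum over flips to $h$.

A *form* is a function on flips that is invariant under translations and under adding constants to $h$. Let $\mathcal H$ be the Hilbert space of forms with scalar product
$$\langle\omega,\omega'\rangle=\mathsf E_p\big[\omega(h,0)\omega'(h,0);\ (h,0)\text{ is a flip}\big].$$
We need two kinds of local forms. For local $g$ let
$$dg(h,x)=\sum_y\big(g(\tau_y(h+1_x))-g(\tau_yh)\big),$$
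so that $\mu=\inf_g\|1+dg\|^2$. For local $\beta$ and $y\neq0$, sum the unit circulations of all squares spanned by $(h,x)$ and $(h,x+y)$, with coefficients $\beta(\tau_xh)$. Linear combinations of these forms are called *circulations*.

The measure $\mathsf P_p$ is invariant under flips and translations. So the scalar product of $\omega$ with such a sum is the expectation of $\beta\operatorname{curl}\omega$. Hence circulations are orthogonal to $1$ and to every $dg$. A form is *harmonic* if it is orthogonal to all $dg$ and to all circulations.

**Proposition 3.1.** *The space of harmonic forms has dimension at most one.*

*Proof.* Call two flips *parallel* if they are opposite sides of a square. Call them *consecutive* if one ends where the other starts and they lie in no common square. A flip is consecutive to at most six others.

For a local form $\varphi$ and a flip $\mathfrak f$ from $h$ to $h'$, put
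$$\Delta\varphi(\mathfrak f)=\operatorname{div}\varphi(h)-\operatorname{div}\varphi(h')+\sum_{\text{squares}\,\ni\,\mathfrak f}\pm\operatorname{curl}\varphi,$$
where $\pm$ is the value of the unit circulation on $\mathfrak f$. Only finitely many terms fail to cancel. The form $\Delta\varphi$ is the sum of a form $dg$ and a circulation. On a torus, $\Delta$ is the Hodge Laplacian of the complex of flips and squares, so it is nonnegative. Letting $L\to\infty$ gives $\langle\varphi,\Delta\varphi\rangle\ge0$.

In each square containing $\mathfrak f$, the two sides that meet $\mathfrak f$ cancel between the divergence and the curl. This leaves the Bochner formula
$$\Delta\varphi(\mathfrak f)=\sum_{\mathfrak f'\text{ parallel}}\big(\varphi(\mathfrak f)-\varphi(\mathfrak f')\big)+2\varphi(\mathfrak f)-T\varphi(\mathfrak f),\qquad T\varphi(\mathfrak f)=\sum_{\mathfrak f'\text{ consecutive}}\varphi(\mathfrak f').\tag{3.1}$$

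The first sum is minus the generator of the Glauber dynamics constrained to keep $(h,0)$ a flip. This is a reversible system of finite range, so local functions are a core for it. The operator $T$ is bounded, symmetric and positivity preserving. Thus $\Delta$ is essentially self-adjoint on local forms, and every harmonic form lies in $\ker\Delta$.

Let $\mathcal Q\ge0$ be the quadratic form of $\Delta$. By (3.1), $\mathcal Q(|\omega|)\le\mathcal Q(\omega)$. So if $\omega\in\ker\Delta$, its positive and negative parts also lie in $\ker\Delta$.

Let $\omega\ge0$ lie in $\ker\Delta$, and put $\varphi=(1-\omega/\eta)_+$. In the identity $\mathcal Q(\omega,\varphi)=0$, the terms coming from parallel and consecutive flips are nonpositive. The remaining term $2\langle\omega,\varphi\rangle$ is at most $2\eta$. Let $\eta\to0$ and use Fatou's lemma. We find that almost surely, if $\omega$ vanishes on a flip, it vanishes on all parallel and consecutive flips.

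We show that these two relations connect all flips among the finite modifications of a typical $h$. Work with order ideals in $\mathbb Z^3$.

Suppose a cube $\mathsf c$ can be added to two such ideals. Then it can be added to their intersection. From the intersection we reach either ideal by adding other cubes one at a time. Hence all flips that add $\mathsf c$ are connected by parallel steps.

Next let $\mathsf c'$ cover $\mathsf c$. Add to the ideal of $h$ all cubes $\le\mathsf c'$, and then remove all cubes $\ge\mathsf c$. This is a finite modification, because $h(x)=p\cdot x+o(|x|)$ with $p\in\mathcal N$. In the new ideal, adding $\mathsf c$ and then $\mathsf c'$ gives two consecutive flips. The covering relation connects $\mathbb Z^3$, so the assertion follows.

By ergodicity, either $\omega=0$ or $\omega>0$ almost everywhere. Every element of $\ker\Delta$ therefore has constant sign, and two nonzero elements cannot be orthogonal. ∎

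### 3.2. Towers

Fix $i$, and regard the edges with $n_i=1$ as particles on the lines parallel to $e_i$. A flip moves one particle by one step along its line. A particle can make $r^+$ successive steps that add cubes, or $r^-$ successive steps that remove cubes, while all other particles stay in place. Define
$$m_i(\mathfrak f)=(r^+\text{ before the flip})\cdot(r^-\text{ after the flip}).$$
This is the number of moves of one particle, of any length, that pass through $\mathfrak f$. The following is Wilson's identity [W], written for this flow. Let $\nabla_j^2$ be the second difference in direction $e_j$.

**Lemma 3.2.** *Let $\phi$ be a function on $\mathbb T_L$ that is constant in direction $e_i$, and let $j\ne i$. For $h\in\mathcal S$,*
$$\operatorname{div}(\phi\,m_i)(h)=\sum_x\nabla_j^2\phi(x)\,\tilde h(x).$$

*Proof.* By symmetry take $i=3$ and $j=1$. A particle contributes $r^+(r^-+1)-(r^++1)r^-=r^+-r^-$ to $\operatorname{div}m_3$.

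On a given line, $\sum r^+$ counts the sites at which $h$ can be raised without changing the neighboring lines. Hence $\sum r^+=\sum_x\min(n_1(x),n_2(x))$. Similarly $\sum r^-=\sum_y\min(n_1(y-e_1),n_2(y-e_2))$.

Put $y=x-e_3$. The variables $n_i$ sum to one around each triangle, so
$$n_1(y-e_1)=1-n_3(y)-n_2(x),\qquad n_2(y-e_2)=1-n_3(y)-n_1(x).$$
Therefore
$$\sum(r^+-r^-)=\sum_x\big(n_1(x)+n_2(x)+n_3(y)-1\big)=\sum_x\big(n_1(x)-n_1(y-e_1)\big)=\sum_x\nabla_1^2\tilde h(x).$$
Multiply by $\phi$, sum over the lines, and sum by parts. ∎

We have $m_i\le(k+1)^2$, where $k$ is the length of the longer run adjacent to the moving particle. On the event of Lemma 2.2(b), for large $K$, this gives
$$\sum_{\mathfrak f\text{ at }h}m_i^2\,\mathbf 1\{m_i>K^2\}\le CL^2/K,\tag{3.2}$$
where the sum is over flips from or to $h$.

Truncations of $m_i$ are local. Letting $L\to\infty$ in (3.2), we see that $m_i\in\mathcal H$, with tails that are uniformly small for $p$ in compact sets. On the torus $\operatorname{div}m_i=0$, so in the limit $\langle m_i,dg\rangle=0$ for all local $g$. By (5.4), with $\{i,j,k\}=\{1,2,3\}$,
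$$\alpha_i:=\langle m_i,1\rangle=\frac{\sin\pi p_j\,\sin\pi p_k}{\pi\sin\pi p_i}.$$
Since $\alpha_i^{-1}=\pi(\cot\pi p_j+\cot\pi p_k)$, we obtain
$$\mathcal A\phi=\alpha_i^{-1}\partial_{e_j}^2\phi\qquad\text{for smooth $\phi$ constant in direction }e_i.\tag{3.3}$$

**Proposition 3.3.** *The mobility is positive and continuous. There is a form $\omega^*$ with $\|\omega^*\|^2=\mu$ and the following property. For every $\delta>0$ there are a local $g$ and circulations $\gamma_i$ such that the forms $j_i=(m_i+\gamma_i)/\alpha_i$ satisfy*
$$\|1+dg-\omega^*\|\le\delta,\qquad\|j_i-\omega^*/\mu\|\le\delta,\qquad\langle j_i,1\rangle=1 .$$

*Proof.* Let $\omega^*$ be the projection of $1$ onto the orthogonal complement of the forms $dg$. It is harmonic, and $\|\omega^*\|^2=\mu$. We have $\langle m_i,\omega^*\rangle=\langle m_i,1\rangle=\alpha_i>0$, so $\mu>0$.

The projection of $m_i$ onto the orthogonal complement of the circulations is also harmonic. By Proposition 3.1 it equals $\alpha_i\omega^*/\mu$. This gives the approximations, and also the dual formula
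$$\frac{\alpha_i^2}{\mu}=\inf_\gamma\|m_i+\gamma\|^2 .$$
Thus both $\mu$ and $1/\mu$ are infima of continuous functions of $p$. Both are upper semicontinuous, so $\mu$ is continuous. ∎

## 4. Asymptotics of the dynamics

### 4.1. Small deformations of a plane

The dynamics *with field* $\lambda(x,t)$ adds a cube at $x$ with rate $e^{\lambda/2}$ and removes one with rate $e^{-\lambda/2}$. A function on $\mathbb T^2\times[0,1]$ is *admissible* if
$$v(x,t)=v_1(x_2,t)+v_2(x_1,t)+v_3(x_1-x_2,t),$$
where the $v_i$ are smooth and vanish at $t=0$. The $i$th term is constant in direction $e_i$. Put $V(x,t)=Av(x/L,t/L^2)$, and define $V_i$ in the same way. A dot denotes the time derivative, so $\dot V=O(\varepsilon)$.

**Theorem 4.1.** *Let $v$ be admissible. Run the dynamics on $\mathcal S$ from $h_0(x)=\lfloor s\cdot x\rfloor$, with a field that satisfies, uniformly,*
$$\lambda(x,t)=\varepsilon\,\big(\mu^{-1}\partial_tv-\mathcal Av\big)(x/L,t/L^2)+o(\varepsilon).$$
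*For all $\eta,K>0$ and all large $L$,*
$$\mathbb P\Big(\max_{x,\ t\le L^2}|\tilde h_t(x)-V(x,t)|>\eta A\Big)\le L^{-K}.$$

*Proof.* Put $\kappa_t=-\sum_i\alpha_i^{-1}\nabla_{j}^2V_i$, with any $j\ne i$ in the $i$th term. Then $\kappa_t$ has zero sum. By (3.3),
$$\kappa=-\varepsilon\mathcal Av+O(\varepsilon/L),\qquad\lambda=\kappa+\dot V/\mu+o(\varepsilon).$$
Write $(\kappa,\tilde h)=\sum_x\kappa(x)\tilde h(x)$. Let $\bar V_t$ be the average of $V(\cdot,t)$, and let $I_t=I(v(\cdot,t/L^2))$.

The proof rests on two claims. In both, the process starts from $\mathbb P_L$.

**Claim 1.** *There is $C$ with the following property. For every $\theta\in(0,1]$ there is a set $\mathcal G\subset\mathcal S$, invariant under adding constants, whose complement is negligible. If $\tau$ is its exit time, then for large $L$, all $t\le L^2$ and all $B\subset\mathcal S$,*
$$\mathbb P(h_t\in B,\ \tau>t)^2\le e^{C\theta^2A^2}\,\varpi\sum_{h\in B}\exp\Big((\kappa_t,\tilde h)-A^2I_t-\theta A|\bar h-\bar V_t|\Big).$$

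**Claim 2.** *For smooth $w\geq0$ and $\eta>0$ there is $c_0>0$ such that, for large $L$ and all $t\le L^2$,*
$$\mathbb P\Big(\Big|\sum_Qw_Q\big(\tilde h_t(y_Q)-V(y_Q,t)\big)\Big|\ge\eta A\Big)\le e^{-c_0A^2}.$$

We first deduce the theorem. By Lemma 2.2(d) and the monotone coupling, Claim 2 also holds for the initial condition $\lfloor s\cdot x\rfloor$.

Cover $\mathbb T^2$ by finitely many balls of radius $\eta$. Fix one of them, a smooth $w\ge0$ supported in it with $\int w=1$, and a site $x$ with $x/L$ in it. For a suitable $C_1$, independent of $\eta$, the field $\lambda'=\lambda+C_1\eta\varepsilon$ dominates all translates of $\lambda$ by at most $3\eta L$. It satisfies the hypothesis of the theorem for the admissible function $v+C_1\mu\eta t$. Let $\mathbb P'$ be the law of the process with field $\lambda'$.

Compare a translate of our process with this one. For every level $z$ and every $Q$ with $w_Q>0$, we get
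$$\mathbb P\big(\tilde h_t(x)\ge z\big)\le\mathbb P'\big(\tilde h_t(y_Q)\ge z-1\big).$$
The events on the right are increasing, and there are at most $n$ of them. Harris' inequality gives
$$\mathbb P\big(\tilde h_t(x)\ge z\big)^n\le\mathbb P'\big(\tilde h_t(y_Q)\ge z-1\text{ for all $Q$ with }w_Q>0\big).$$
Take $z=V(x,t)+C_2\eta A$ with $C_2$ large. By Claim 2, the right side is at most $e^{-c_0A^2}$. Since $n\le A^{3/2}$, we obtain
$$\mathbb P\big(\tilde h_t(x)\ge V(x,t)+C_2\eta A\big)\le e^{-c_0A^{1/2}}.$$

Lower deviations are treated in the same way. Take a union bound over sites and integer times. The probability that a given site has more than $A^{1/2}$ attempts in a unit of time is at most $e^{-A^{1/2}}$, which covers the remaining times. Since $\eta$ is arbitrary, the theorem follows. It remains to prove the claims.

*Proof of Claim 1.* Take $g$ and $j_i$ from Proposition 3.3 with $\delta=\theta^2$. For $\vartheta=\pm\theta$ put
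$$U_t(h)=(\kappa_t,\tilde h)-A^2I_t+\vartheta A(\bar h-\bar V_t)+\sum_x\big(\vartheta\varepsilon-\dot V(x,t)/\mu\big)\,g(\tau_xh).$$
The last sum is $O(A)$, and its time derivative is $O(\varepsilon)$. The increment $dU$ of $U$ along a flip satisfies
$$\lambda-dU=(\dot V/\mu-\vartheta\varepsilon)(1+dg)+o(\varepsilon).\tag{4.1}$$

Define a function on flips by $J=\sum_i\dot V_i\,j_i$. In the circulation part of $j_i$, we weight each square by the value of $\dot V_i$ at its first site. This changes $J$ by $O(\varepsilon/L)$ and makes that part divergence free. Lemma 3.2 then gives the exact identity
$$\operatorname{div}J=-(\dot\kappa_t,\tilde h).\tag{4.2}$$

Let $P_t(h)=\mathbb P(h_t=h,\ \tau>t)$ and $R=P_te^{-U_t/2}$, where $\mathcal G$ is chosen below. Consider a flip, and use primes for values at its endpoint. By the forward equation, its contribution to $\sum_hP\dot Pe^{-U}$ is
$$\big(Pe^{\lambda/2}-P'e^{-\lambda/2}\big)\big(P'e^{-U'}-Pe^{-U}\big)=2RR'\cosh\frac{\lambda-dU}2-R^2e^{\lambda/2}-R'^2e^{-\lambda/2}.$$
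By Taylor expansion this is at most
$$-(R'-R)^2+\frac\lambda2(R'^2-R^2)+\frac{R^2+R'^2}8\Big((\lambda-dU)^2-\lambda^2+C\varepsilon^3\Big).$$
Write $\lambda=J+(\lambda-J)$ in the second term, and use
$$\frac{\lambda-J}2(R'^2-R^2)-(R'-R)^2\le\frac{(\lambda-J)^2}8(R^2+R'^2).$$
Summing over flips gives $\frac d{dt}\sum R^2\le\sum R^2W$, where
$$W=-\dot U-\operatorname{div}J+\frac14\sum_{\mathfrak f\text{ at }h}\Big(J^2-2\lambda J+(\lambda-dU)^2\Big)+CL^2\varepsilon^3 .$$
All sums over $h$ converge, because the number of jumps has Poisson tails.

By (4.2), the terms that are linear in $\tilde h$ cancel. Since $A^2\dot I_t=\sum_x\kappa\dot V+o(\varepsilon^2L^2)$, we get
$$-\dot U-\operatorname{div}J=\sum_x(\kappa+\vartheta\varepsilon)\dot V+o(\varepsilon^2L^2).\tag{4.3}$$

In the sum over flips, insert (4.1) and truncate the $m_i$ by means of (3.2). Up to a small error, what remains is $\varepsilon^2$ times finitely many sums of local functions. Their weights range over a compact subset of $C(\mathbb T^2)$ as $t$ varies.

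Let $\mathcal G$ be the set on which Lemma 2.2(b) holds, and on which Lemma 2.2(a) holds for these sums with a sufficiently small tolerance. Flips from $h$ and flips to $h$ contribute equal means. By Proposition 3.3, on $\mathcal G$ the third term of $W$ equals, up to $C\delta\varepsilon^2L^2$,
$$\frac12\sum_x\Big[\frac{\dot V^2}\mu-2\Big(\kappa+\frac{\dot V}\mu\Big)\dot V+\mu\Big(\frac{\dot V}\mu-\vartheta\varepsilon\Big)^2\Big]=-\sum_x(\kappa+\vartheta\varepsilon)\dot V+\frac\mu2\theta^2\varepsilon^2L^2 .$$
Together with (4.3), this gives $W\le C\theta^2A^2/L^2$ on $\mathcal G$, which contains the support of $R$.

At time zero $\sum R^2\le\varpi e^{O(A)}$. Hence $\sum R^2\le\varpi e^{C\theta^2A^2}$ for $t\le L^2$. Split $B$ according to the sign of $\bar h-\bar V_t$, take $\vartheta$ of the opposite sign on each part, and apply the Cauchy–Schwarz inequality. ∎

*Proof of Claim 2.* Suppose that $B$ is invariant under adding constants. Summing over the constants in Claim 1 gives
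$$\mathbb P(h_t\in B,\ \tau>t)^2\le Ce^{C\theta^2A^2}\,\mathbb E_L\big[e^{(\kappa_t,\tilde h)-A^2I_t};B\big].\tag{4.4}$$
If $B$ is negligible for $\mathbb P_L$, then the right side is negligible, by the Cauchy–Schwarz inequality and (2.2).

This applies to the event of Lemma 2.2(c). It also applies to the set of neighbors of $\mathcal G^c$, since each configuration has at most $2L^2$ neighbors. The total jump rate is at most $CL^2$, so the event $\tau\le L^2$ is negligible.

Next take $B=\{|\bar h-\bar V_t|\ge\eta A\}$. Claim 1 and (2.2) bound the squared probability by $\exp\big((C\theta^2-\theta\eta+o(1))A^2\big)$. The exponent is negative for small $\theta$.

Finally, write $w^0=w-\int w=-\mathcal Aw'$, and let $v$ stand for $v(\cdot,t/L^2)$. Let $B$ be the event
$$L^{-2}\sum_xw^0(x/L)\big(\tilde h(x)-\bar h\big)\ge A\int w^0v+\eta A .$$
We have $I(v+zw')=I(v)+z\int w^0v+z^2I(w')$. For $z>0$, Chebyshev's inequality and (2.2) bound the expectation in (4.4) by $\exp\big((z^2I(w')-z\eta+o(1))A^2\big)$. Choose first $z$ small and then $\theta$ small. The opposite deviation is treated in the same way.

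Outside these events, the sum in Claim 2 is $O(\eta A)$. ∎

This completes the proof of Theorem 4.1. ∎

### 4.2. The hydrodynamic limit

*Proof of Theorem A.* The statement about $\mu$ is part of Proposition 3.3. The rest follows from three claims.

**Claim 3.** *Almost surely, every subsequence of $u_N$ has a further subsequence that converges locally uniformly to a continuous function.*

**Claim 4.** *Almost surely, every such limit is a solution of (1.1) in $D$.*

**Claim 5.** *Let $u$ and $u'$ be solutions in $D$ with constants $c\ge c'$. Suppose that $u\le u'$ outside $D$, and that $u\le u'+M$ at $t=0$, where $M>0$. For every $\eta>0$ there is $\gamma>0$ such that*
$$u\le u'+2\eta+Me^{-\gamma(c-c')t/M}.$$

Indeed, every limit equals $u_0$ at $t=0$ and outside $\bar D$, and hence outside $D$ by continuity. Claim 5 with $c=c'$ and $M,\eta\to0$ shows that there is only one such solution. It remains to prove the claims.

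*Proof of Claim 3.* We use Davies' method. The chain has at most $e^{CN^2}$ states, and their reversible weights differ by factors of at most $e^{CN^2}$. The total jump rate is at most $CN^2$.

Fix a state $h$ and let $d(h')=\sum_x|h'(x)-h(x)|$. For $0<z\le1$, conjugation by $e^{zd}$ multiplies the off-diagonal entries of the symmetric part of the generator by $\cosh z$. So the transition probabilities satisfy
$$P_t(h,h')\le\exp\big(CN^2+CN^2tz^2-z\,d(h')\big).$$
Height functions are Lipschitz, so $\max|h-h'|\ge\eta N$ implies $d(h')\ge c_4\eta^3N^3$. Take $z$ to be a large multiple of $1/N$. We find $t_\eta>0$ such that, for $t\le t_\eta N^2$, the probability of such a displacement is at most $e^{-N^2}$.

A union bound over integer times, Poisson tails between them, and the Borel–Cantelli lemma give asymptotic equicontinuity in time. In space it is automatic. ∎

*Proof of Claim 4.* Property 1 of a solution is inherited from height functions. We check property 2 at maxima; minima are symmetric.

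Suppose it fails for a continuous $u$. Take the parabolic Taylor polynomial of the test function at the bad point $(\hat x,\hat t)$, add a small multiple of $|x-\hat x|^2+\hat t-t$, and perturb slightly. Since $\mu$ is continuous, we obtain
$$\psi=bt+l\cdot x+\tfrac12x\cdot Xx$$
and a closed cylinder $Z\subset D\times(0,\infty)$, both with rational data, such that
$$\nabla\psi\in\mathcal N\quad\text{and}\quad b>\mu(\nabla\psi)\big(\mathcal A_{\nabla\psi}\psi-c\big)\quad\text{on }Z,\tag{4.5}$$
and such that the maximum of $u-\psi$ over $Z$ exceeds its maximum over the bottom and side of $Z$. There are countably many pairs $(\psi,Z)$. So it suffices to rule this out almost surely for one pair.

Put $L=\lfloor N^{13/25}\rfloor$ and $A=L^2/N$. Then $A\sim L^{1/13}$ and $\varepsilon=1/N$. Let $\psi_0(y,t)=b(t-1)+\frac12y\cdot Xy$. The squares $y_2^2$, $y_1^2$, $(y_1-y_2)^2$ span all quadratic forms. Hence there is an admissible $v$ with
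$$v=\psi_0+\eta\,(|y|^2+1-t)\qquad\text{for }|y|\le\tfrac14,\quad\tfrac12\le t\le1 .$$
By (4.5), we can choose $\eta>0$ so small that $\mu(p)^{-1}\partial_tv-\mathcal A_pv\ge-c$ on this set, for all $p\in\nabla\psi(Z)$.

For each site $x_0$ and integer $t_0$ with $(x_0/N,t_0/N^2)$ in $Z$, or within one time step of it, put $p^L=\nabla\psi(x_0/N)$. Let $H$ be the process of Theorem 4.1 for this slope, with field $\varepsilon(\mu(p^L)^{-1}\partial_tv-\mathcal A_{p^L}v)$. We drive it by the clocks of our dynamics in the box of side $L$ centered at $x_0$, during the time interval $[t_0-L^2,t_0]$.

Theorem 4.1 holds along every convergent sequence of slopes, and $\mu$ is continuous. So its bound is uniform in $(x_0,t_0)$. By (2.1) and the Borel–Cantelli lemma, almost surely for large $N$ all these processes satisfy
$$|H_t(y)-p^L\cdot y-V(y,t)|\le\eta A/100\qquad(|y|\le L/4,\ t\le L^2).\tag{4.6}$$

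Now suppose that a limit of $u_N$ has the property above. Then for infinitely many $N$ the function $h_t(x)-N\psi(x/N,t/N^2)$ comes within $1$ of its supremum over the rescaled cylinder at some point $(x_0,t_*)$. This point is at macroscopic distance from the bottom and side.

Let $t_0=\lceil t_*\rceil$ and $k_0=h_{t_*}(x_0)$. Since $\psi$ is quadratic and $A=L^2/N$,
$$h_{t_0-L^2+t}(x_0+y)\le k_0+p^L\cdot y+A\psi_0(y/L,t/L^2)+2$$
for $|y|\le L/4$ and $0\le t\le t_*-t_0+L^2$.

We have $v-\psi_0\ge\eta/25$ at $t=L^2/2$, and also for $L/5\le|y|\le L/4$ at later times. On these sets (4.6) gives
$$h\le H+k,\qquad k=\lceil k_0+2-3\eta A/100\rceil .$$
Inside this cylinder the field of $H$ is at least $-c/N$, which is the field of $h$. By the monotone coupling, the inequality holds inside as well. At $(x_0,t_*)$ it gives $k_0\le k_0+4-\eta A/50$, which is false for large $N$. ∎

*Proof of Claim 5.* Let
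$$\rho(z)=\eta\log\big(1+e^{z_1/\eta}+e^{z_2/\eta}\big).$$
Then $\rho\ge h_\emptyset$, $\rho(0)<2\eta$, and $\nabla\rho\in\mathcal N$ everywhere. Let $\gamma$ be the minimum of $\mu(\nabla\rho)$ on $\bar D-\bar D$, and put $G(t)=Me^{-\gamma(c-c')t/M}$.

If the claim fails, then for some $T,\delta>0$ the function
$$u(x,t)-u'(y,t)-\rho(x-y)-G(t)-\frac{\delta}{T-t}$$
has a positive maximum on $\bar D\times\bar D\times[0,T)$. By property 1, its first three terms add up to at most $u-u'$, evaluated at either $(x,t)$ or $(y,t)$. So at every maximum $t>0$ and $x,y\in D$.

Give $u'$ its own time variable $t'$ and subtract $|t-t'|^2/\beta$. For small $\beta$ the maximum is still interior. The theorem on sums gives limiting jets $(b,\xi,X)$ for $u$ and $(b',\xi,Y)$ for $u'$, with
$$\xi=\nabla\rho(x-y)\in\mathcal N,\qquad X\le Y,\qquad b-b'=G'(t)+\frac\delta{(T-t)^2}>-\gamma(c-c').$$
The coefficients of (1.1) are continuous near $\xi$, so property 2 applies to these jets. It gives $b-b'\le-\mu(\xi)(c-c')\le-\gamma(c-c')$, a contradiction. ∎

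Theorem A is proved. ∎

### 4.3. Growth from the empty plane partition

*Proof of Theorem B.* Couple our process $h$ below the stationary one. MacMahon's formula gives $\mathbb E\,e^{|\Pi|/2N}\le e^{CN^2}$ in equilibrium, and the jump rate is at most $C(1+|\Pi|)$. So almost surely, for large $N$, both processes have volume at most $CN^3$ up to time $N^3$.

A plane partition with $h(x)-h_\emptyset(x)=k$ has volume at least $k^2|x|_\infty$. Hence $0\le h-h_\emptyset\le CNR^{-1/2}$ outside the disc of radius $RN$. Let $h^R$ be the process that is frozen outside this disc. The monotone coupling gives
$$h^R\le h\le h^R+CNR^{-1/2}+1 .$$
By Theorem A, the rescaled $h^R$ converges to a solution $u^R$ in the disc $D_R$. Therefore $u_N$ converges to $u=\lim_{R\to\infty}u^R$. This limit is uniform, so $u$ is a solution in $\mathbb R^2$.

For $c>0$ put $u^c_*(x)=c^{-1}u_*(cx)$. This function is $C^1$. Where its gradient lies in $\mathcal N$, it is smooth and satisfies $\nabla\sigma(\nabla u_*^c)=cx/2$. Taking the divergence shows that it is a stationary solution with constant $c$. Also, $u_*^c-h_\emptyset$ is nonnegative and tends to zero at infinity.

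Claim 5 gives $u^R\le u_*$, so $u\le u_*$. For $c>1$, let $\delta_R$ be the supremum of $u_*^c-h_\emptyset$ outside $D_R$. Apply Claim 5 to $u^c_*-\delta_R$ and $u^R$. Since $u\ge u^R$, we obtain
$$\liminf_{t\to\infty}\ \inf_x\big(u(x,t)-u^c_*(x)\big)\ge-\delta_R .$$
Let $R\to\infty$ and then $c\to1$. ∎

## 5. Appendix

### 5.1. Gibbs measures and surface tension

The facts in this subsection and the next are from [CKP], [KOS], [Sh].

For $p\in\mathcal N$ there is a unique translation invariant ergodic Gibbs measure $\mathsf P_p$ with $\mathsf E_pn_i=p_i$. The Gibbs property means that it is conditionally uniform in every finite region. It depends continuously on $p$. Among translation invariant measures of mean slope $p$, it is the unique maximizer of the specific entropy, and the maximum is $-\sigma(p)$.

Let $P_\nu(\zeta)=\nu_1\zeta_2^{-1}+\nu_2\zeta_1+\nu_3$ and
$$F(\nu)=\int_{|\zeta_1|=|\zeta_2|=1}\log|P_\nu(\zeta)|\,d\zeta,\tag{5.1}$$
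where $d\zeta$ is the Haar probability measure. If the $\nu_i$ satisfy the strict triangle inequalities, then $P_\nu$ has exactly two zeros on this torus, both transversal, and $F$ is smooth near $\nu$. At $\nu_i=\sin\pi p_i$,
$$\frac{\partial F}{\partial\log\nu_i}=p_i,\qquad\sigma(p)=\sum_ip_i\log\nu_i-F(\nu).$$
The function $B\mapsto F(e^{B_1},e^{B_2},1)$ is $C^1$ and is the Legendre transform of $\sigma$. Its difference from $h_\emptyset(B)$ is nonnegative and tends to zero at infinity.

### 5.2. Dimers on the torus

Periodic height functions modulo constants are dimer covers of the honeycomb torus. With weights $\nu_i(x)$ on the edges of the triangle $(x,x+e_1,x-e_3)$, the Kasteleyn operator is
$$K\phi(x)=\nu_1(x)\phi(x-e_2)+\nu_2(x)\phi(x+e_1)+\nu_3(x)\phi(x).\tag{5.2}$$
The partition function $Z$ is one half of a signed sum of the four determinants of $K$ with periodic or antiperiodic boundary conditions. For any unitary twist of the boundary conditions, $|\det K|\le Z$. For constant weights, averaging $\log|\det K|$ over all twists gives
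$$\log Z\ge L^2F(\nu).\tag{5.3}$$

### 5.3. The speed of tower growth

Let every move of one particle of type $i$ that adds cubes occur with rate one, whatever its length. This growth process has $\mathsf P_p$ as a stationary measure [T1]. By the definition of $m_i$, the mean number of cubes added per site and unit time is $\langle m_i,1\rangle$. Chhita and Ferrari [CF] proved that this speed is given by the formula of Borodin and Ferrari [BF]:
$$\langle m_i,1\rangle=\frac{\sin\pi p_j\,\sin\pi p_k}{\pi\sin\pi p_i}.\tag{5.4}$$

### 5.4. The monotone coupling and two general facts

Attach to each site two Poisson processes of intensity one on $[0,\infty)\times[0,2]$. At a point $(t,z)$ of the first, attempt to add a cube if $z\le e^{\lambda/2}$. At a point of the second, attempt to remove one if $z\le e^{-\lambda/2}$.

If $h\le h'$ and $h(x)=h'(x)$, then a cube that can be added to $h$ at $x$ can also be added to $h'$. The reverse holds for removal. So this coupling preserves the order when the initial data, the boundary values and the fields are ordered. It also commutes with adding integers.

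Heights are increasing functions of the first Poisson process and decreasing functions of the second. By Harris' inequality [LP, Theorem 20.4], events that are increasing in the heights are therefore positively correlated when the initial condition is deterministic.

For a particle system with bounded rates of finite range, local functions are a core for the generator. This holds on continuous functions and in $L^2$ of any invariant measure [Li, Theorem I.3.9 and Proposition IV.4.1].

We use the theorem on sums [CIL, Theorem 3.2] in the following form. Let $u,u'$ be continuous and $\phi$ smooth, and let $u(z)-u'(z')-\phi(z-z')$ have an interior local maximum. Then there are matrices $X\le Y$ such that $(\nabla\phi,X)$ is a limiting superjet of $u$ at $z$, and $(\nabla\phi,Y)$ is a limiting subjet of $u'$ at $z'$.
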